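\documentclass[11pt]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Equidistribution of closed geodesics and spheres for the Weil--Petersson metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that closed Weil--Petersson geodesics, weighted by their inverse unstable Jacobians, equidistribute to the Liouville measure on every moduli space of Riemann surfaces, and we determine their weighted count. As there are infinitely many of bounded length, we count those of length about $T$ whose systole stays above $T^{-\xi}$, for any $2/3<\xi<2$.

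We also prove that almost every ray from \emph{every} Riemann surface equidistributes, and so do large spheres.

Both results come from a large deviation estimate for cusp excursions whose error is smaller than any power of time. No rate of mixing is used.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be an orientable surface of finite type whose Teichm\"uller space $\T$ has real dimension $n\ge2$. Let $\Gamma$ be the mapping class group of $S$, or a subgroup of finite index, modulo the kernel of its action on $\T$. The Weil--Petersson metric makes $M=\T/\Gamma$ an incomplete, negatively curved orbifold of finite volume. Its geodesic flow $\phi_t$ is defined almost everywhere on $T^1M$ and preserves the Liouville probability measure $\mu$.

Burns--Masur--Wilkinson \cite{BMW} proved that this flow is ergodic and mixing. They list the equidistribution of closed orbits among the properties of compact negatively curved manifolds that one hopes to recover for it. Brock--Masur--Minsky \cite{BMM} showed that closed orbits are dense and that the topological entropy is infinite. Hamenst\"adt \cite{Ham} showed that measures on closed orbits are dense among the ergodic ones. For Anosov flows, counting and equidistribution are due to Margulis \cite{Mar} and Bowen \cite{Bow}, and the weighted version that produces the Liouville measure is due to Parry \cite{Par}; see also \cite{HO}. For the Teichm\"uller flow, see Eskin--Mirzakhani \cite{EM}.

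The obstacle in the Weil--Petersson case is that closed geodesics form a null set, and a priori most of them could stay near the boundary. Gadre--Matheus \cite{GM} studied the cusp excursions of Liouville-random geodesics. In this article, we obtain estimates for excursions that are strong enough to be passed to null sets: to closed geodesics, and to the geodesics issuing from one given point.

\subsection{Closed geodesics}
An element $g\in\Gamma$ translates along a geodesic of $\T$, its axis, exactly when it is pseudo-Anosov \cite{DW,W03}. Let $|g|$ be the translation length. Let $\Lambda(g)$ be the unstable Jacobian, that is, the modulus of the product of the expanding eigenvalues of the linearised return map. We write $\int_gF$ for the integral of $F\colon T^1M\to\mathbb R$ over the tangent vectors to the axis, modulo the centraliser of $g$. For primitive $g$ in a torsion-free $\Gamma$, this is the integral over the closed orbit.

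Products of high powers of Dehn twists give infinitely many closed geodesics of bounded length. We obtain a finite set by bounding the systole from below.

\begin{theorem}\label{t.closed}
Fix $2/3<\xi<2$ and $\Delta>0$. Let $\cP_T$ be the set of conjugacy classes of pseudo-Anosov elements $g\in\Gamma$ such that $T<|g|\le T+\Delta$ and every surface on the axis of $g$ has systole at least $T^{-\xi}$. Then, for every bounded continuous $F\colon T^1M\to\mathbb R$,
\[
\lim_{T\to\infty}\ \sum_{g\in\cP_T}\frac1{\Lambda(g)}\int_gF=\Delta\int F\,d\mu .
\]
Moreover, for every $\eps>0$, the classes along which the average of $F$ differs from $\int F\,d\mu$ by more than $\eps$ contribute $o(1)$ to the sum.
\end{theorem}

For $F=1$, this is a weighted prime geodesic theorem. The condition $\xi>2/3$ makes the cut-off negligible for random geodesics, by the elementary estimate \eqref{e.vol} below. The condition $\xi<2$ is a limitation of the proof, explained in Remark \ref{r.cutoff}. We do not prove that the cut-off can be removed.

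\subsection{Spheres}
Let $\nu_x$ be the round probability measure on $T^1_x\T$. Ergodicity describes $\nu_x$-typical rays for almost every $x$, but says nothing about a given $x$. For the Teichm\"uller flow, the passage to every base point is a theorem of Chaika--Eskin \cite{CE}.

\begin{theorem}\label{t.sphere}
Let $x$ be any point of $\T$. For $\nu_x$-almost every $v$ and all bounded continuous $F$,
\[
\lim_{T\to\infty}\frac1T\int_0^TF(\phi_tv)\,dt=\int F\,d\mu .
\]
Moreover, $\int F(\phi_Tv)\,d\nu_x(v)\to\int F\,d\mu$ as $T\to\infty$.
\end{theorem}

\subsection{Large deviations for excursions}
For a simple closed curve $\alpha$ with length function $\ell_\alpha$, set $f_\alpha=\ell_\alpha^{1/2}$ and $\delta=\min(1,\min_\alpha f_\alpha)$. The \emph{size} of $\alpha$ on a geodesic segment is
\[
B_\alpha=\int f_\alpha^{-4}\,\one[f_\alpha\le 1/2]\,dt .
\]
It is large for deep excursions and also for long ones. A segment is \emph{$(T,\eta)$-crowded} if its length is at most $T$, if $\delta\ge T^{-4}$ along it, and if
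\[
\#\{\alpha: B_\alpha\ge b\}>T^\eta\bigl(1+Tb^{-2/9}\bigr)\quad\text{for some } b\ge1 .
\]
Let $\gamma_v$ be the geodesic with initial vector $v$. Our main tool is:

\begin{theorem}\label{t.ld}
For all $\eta,k>0$, the set of $v$ such that $\gamma_v$ has a $(T,\eta)$-crowded initial segment has Liouville measure $O(T^{-k})$.
\end{theorem}

An excursion of large size has a small Clairaut integral. Where the geodesic enters the cusp, this integral increases strictly if we twist the endpoint about $\alpha$, because distance functions are convex. So such an excursion is unlikely whatever the past may be, provided that the density of endpoints varies slowly. The crucial point is a bound for this variation that uses no hyperbolicity (Lemma \ref{l.fine}).

\subsection{Organisation of the paper}
Section \ref{s.cusp} reviews the cusp geometry and establishes a Clairaut relation with exponentially small error. In Section \ref{s.jac}, we estimate Jacobians of the exponential map. We then prove Theorem \ref{t.ld} in Section \ref{s.exc}, and use it in Section \ref{s.return} to control returns to fixed compact sets. Finally, Section \ref{s.app} contains the proofs of Theorems \ref{t.closed} and \ref{t.sphere}.

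The constants $c,C>0$ may change from line to line and may depend on parameters that have been fixed. The time $T$ is always large in terms of those parameters.

\section{Cusp geometry}\label{s.cusp}

\subsection{Length functions}
Any two points $x,y\in\T$ are joined by a unique geodesic $[x,y]$ in $\T$, the completion of $\T$ is $\mathrm{CAT}(0)$, and each $f_\alpha$ is convex \cite{W03,W08}. Call $\alpha$ \emph{short} if $f_\alpha\le1$. Short curves are disjoint, so there are at most $n/2$ of them at any point.

We write $|X|$ for the Weil--Petersson norm, $i$ for the complex structure, and
\[
\zeta_\alpha(X)=df_\alpha(X)+i\,df_\alpha(iX).
\]
We drop the index when there is only one curve. Wolpert \cite[\S1.2]{W08} proved that, for distinct curves $\alpha,\beta$ which are disjoint and of bounded length,
\begin{gather}
|\nabla f_\alpha|^2=\tfrac1{2\pi}+O(f_\alpha^6),\qquad \zeta_\alpha(\nabla f_\beta)=O(f_\alpha^3f_\beta^3),\label{e.grad}\\
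\Hess f(X,X)=\frac3f\,df(iX)^2+\cE(X,X),\qquad 0\le\cE(X,X)\le Cf^3|X|^2.\label{e.hess}
\end{gather}
With $e(X,Y)=\cE(X,Y)+i\cE(X,iY)$, the last formula reads
\begin{equation}\label{e.zeta}
X(\zeta(Y))=\zeta(\nabla_XY)-\frac{3i}f\,\im\zeta(X)\,\zeta(Y)+e(X,Y).
\end{equation}
In particular $|\zeta(\dot\gamma)|'=O(f^3)$ along a geodesic, as observed in \cite{BMW,BMMW1}.

The function $\delta$ is Lipschitz and comparable to the distance to the boundary of $\T$. On a segment of length $l\ge1$, at most $Cl$ curves satisfy $f_\alpha\le1/2$ somewhere, since each of them stays short for a definite time. We take three facts from \cite{BMW}:
\begin{itemize}
\item a ball of radius $c\delta^C$ meets boundedly many of its $\Gamma$-translates;
\item $\|D_v\phi_t\|\le C(\min_{[-t,t]}\delta(\gamma_v))^{-C}$ for $0\le t\le1$;
\item $\mu(\delta\le a)\le Ca^4$.
\end{itemize}
A geodesic that reaches $\delta\le a$ spends time at least $ca$ in $\{\delta\le2a\}$. Hence, as in \cite{GM},
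\begin{equation}\label{e.vol}
\mu\bigl\{v:\min_{[0,T]}\delta(\gamma_v)\le a\bigr\}\le CTa^3 .
\end{equation}

We use the following elementary fact twice.

\begin{lemma}\label{l.convex}
If $u$ is convex on an interval, $0\le u\le a$, and $u''\ge\kappa$ on a set $E$, then $|E|\le 4\sqrt{a/\kappa}$.
\end{lemma}

\begin{proof}
Suppose that $u$ is increasing. After half of $E$ has elapsed, $u'\ge\kappa|E|/2$. So $a\ge\kappa|E|^2/4$. In general, treat the two monotone pieces separately.
\end{proof}

\subsection{Curvature}
Tangent vectors are harmonic Beltrami differentials. By \cite{W17}, their supremum norm is comparable to
\[
\|X\|=|X|+\max_{\alpha\text{ short}}|\zeta_\alpha(X)|/f_\alpha\le C|X|/\delta .
\]
The Tromba--Wolpert formula \cite{W86} expresses the curvature tensor $R$ by integrals $\int\mathsf D(X_1\bar X_2)X_3\bar X_4$, where $\mathsf D=-2(\Delta_{\rm hyp}-2)^{-1}$ has norm at most one on every $L^p$. Therefore
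\begin{equation}\label{e.curv}
|R(X_1,X_2,X_3,X_4)|\le C\,|X_1|\,|X_2|\,\|X_3\|\,\|X_4\|,
\end{equation}
and the same holds with the norms distributed among the four vectors in any order. We set $Q(X,V)=-R(X,V,V,X)\ge0$. By \cite{W19}, the sectional curvatures are at most $-c\,\delta^N$, for an exponent $N$ depending only on $S$.

\subsection{The Clairaut integral}
For a short curve $\alpha$, let
\[
\Theta=f^3\,i\nabla f=\tfrac14\,i\nabla\ell^2 .
\]
This is a multiple of the Fenchel--Nielsen twist field. It is Hamiltonian, so its flow preserves the volume and $f$. By \eqref{e.grad} and \eqref{e.hess}, $\|\Theta\|+|\nabla\Theta|\le Cf^2$. Let $\cS(X,Y)=\langle\nabla_X\Theta,Y\rangle+\langle\nabla_Y\Theta,X\rangle$, so that
\[
\langle\Theta,\dot\gamma\rangle'=\tfrac12\cS(\dot\gamma,\dot\gamma)
\]
along geodesics. The next lemma plays the role of the quasi-Clairaut relation for surfaces in \cite{BMMW2}.

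\begin{lemma}\label{l.clairaut}
We have $|\cS|\le Ce^{-c/\ell}$.
\end{lemma}

\begin{proof}
Write $X$ in Fermi coordinates along the closed geodesic $\alpha$. Then $d\ell(X)=\int_\alpha\re X\,ds$, and Wolf's formula \cite[Theorem 1.1]{Wolf} states that
\[
\Hess\ell(X,X)=\int_\alpha\mathsf D(|X|^2)\,ds+\int_\alpha \im X\,(1-\partial_s^2)^{-1}\im X\,ds ,
\]
where $|X|^2$ is the pointwise norm. By the Laurent expansion in the collar \cite[\S3]{W12}, a unit vector $X$ is constant along $\alpha$ up to $O(e^{-c/\ell})$. So the last integral equals $d\ell(iX)^2/\ell+O(e^{-c/\ell})$, and
\[
\tfrac12\Hess\ell^2(X,X)=\ell\int_\alpha\mathsf D(|X|^2)\,ds+d\ell(X)^2+d\ell(iX)^2+O(e^{-c/\ell}).
\]
The main term is invariant under $X\mapsto iX$. Since $\cS(X,X)=-\frac12\Hess\ell^2(X,iX)$, the lemma follows.
\end{proof}

We also need to differentiate these estimates.

\begin{lemma}\label{l.deriv}
We have $|\nabla R|\le C\delta^{-3}$ and $|\nabla\cS|\le C\delta^{-C}e^{-c/\ell}$. For every $\eta>0$,
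\[
|\nabla_Y\cE|\le C\delta^{-\eta}f^3\|Y\|,\qquad
|(\nabla_YR)(X,V,V,X)|\le C\delta^{-\eta}\sqrt{Q(X,V)}\;|X|\,\|V\|\,\|Y\| .
\]
\end{lemma}

\begin{proof}
Use the harmonic Beltrami differentials at the given point as a chart, with an $L^2$-orthonormal basis. At the origin, the metric is the identity matrix and its first derivatives vanish. By \cite{W17}, its $k$-th derivative at the origin in directions $Y_1,\dots,Y_k$ is $O_k(\prod\|Y_j\|)$. This gives the first bound.

Regard $\T$ as the diagonal of quasi-Fuchsian space, and consider a $\|\cdot\|$-ball of definite radius in the complexified chart. On this ball, each length function extends holomorphically with positive real part. The coefficients of the metric extend holomorphically and are $O(\delta^{-2})$, because the K\"ahler form is obtained by differentiating McMullen's bounded holomorphic one-form (\cite{McM}; see \cite[\S5]{BMW}).

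Fix a small $\eta'>0$ and let $\varrho=c\delta^{\eta'}$. Taylor's formula to an order greater than $2/\eta'$ shows that the metric stays within $1/2$ of the identity on the ball of radius $2\varrho$. By Harnack's inequality, lengths change there by a bounded factor. So the coefficients of $R$, $\cE$ and $\cS$ are holomorphic and $O(\delta^{-C})$ on the ball of radius $\varrho$. At its real points, both norms of a constant vector field are at most $C$ times their values at the origin; for $\|\cdot\|$ this follows from Cauchy's estimate for $\log\ell_\alpha$.

Now restrict to the line $s\mapsto sY$, with $\|Y\|=1$. Suppose that a holomorphic function on $|s|<\varrho$ is bounded by $m_1$, and by $m_0\le m_1$ on the real diameter. Interpolating between $m_0$ and Cauchy's bound for a high derivative, we find that its first two derivatives on $[-\varrho/2,\varrho/2]$ are $O(\varrho^{-2}m_0(m_1/m_0)^{\eta'})$. This gives the bounds for $\nabla\cS$ and $\nabla\cE$.

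For the last bound, apply this to $u(s)=Q(X,V)$, with $X$ and $V$ constant and $m_0=C|X|^2\|V\|^2$. Since $u\ge0$, Glaeser's inequality \cite{Gla} gives $u'(0)^2\le Cu(0)(\sup|u''|+\varrho^{-2}m_0)$. It remains to take $\eta'$ small.
\end{proof}

\subsection{Active curves}
Given $\eps>0$, call $\alpha$ \emph{active} for a unit vector $v$ if $\Hess\ell_\alpha(v,v)\ge\ell_\alpha^{2+\eps}$. By Lemma \ref{l.convex}, along any geodesic,
\begin{equation}\label{e.active}
\text{the time during which $\alpha$ is active and $a/2<f_\alpha\le a$ is at most $Ca^{-1-\eps}$.}
\end{equation}

\begin{lemma}\label{l.active}
For each $\eps>0$ there is $\eps'>0$ such that, where $\delta$ is small enough, every unit vector has an active curve with $f_\alpha\le\delta^{\eps'}$.
\end{lemma}

\begin{proof}
Fix a small $\tau>0$. One of the intervals $(l,l^\tau]$, with $l=\delta^{2\tau^j}$ and $0\le j\le n$, contains the length of no simple closed geodesic. Let $\sigma$ be the non-empty set of curves of length at most $l$.

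Remove from the surface cusp neighbourhoods of a small fixed area. By the Fourier expansion in a cusp, they carry at most half of $\int|v|^2dA$. Every remaining point is within distance $C(1+\tau|\log l|)$ of the collar of some $\alpha\in\sigma$, and this collar has half-width $|\log\ell_\alpha|+O(1)$. Wolpert \cite[\S1.2]{W08} proved that
\[
\Hess\ell_\alpha(v,v)\ge c\int|v|^2e^{-2d(\cdot,\alpha)}\,dA .
\]
So some $\alpha\in\sigma$ satisfies $\Hess\ell_\alpha(v,v)\ge c\,\ell_\alpha^2\,l^{C\tau}$. It is active if $C\tau<\eps$ and $l$ is small.
\end{proof}

\section{Jacobians}\label{s.jac}

\subsection{The variation formula}
Fix $x\in\T$. Let $V$ be the gradient of $d(x,\cdot)$, and let $U=U_x$ be its Hessian on $V^\perp$. Define $J(x,y)=J(y,x)$ by the formula $dy=J(x,y)\,dv\,dt$ for the volume in polar coordinates $y=\gamma_v(t)$. Along a ray from $x$,
\[
(\log J)'=\tr U,\qquad U'+U^2=\cR,\qquad\text{where }\langle\cR X,X\rangle=Q(X,V).
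\]
Put $\psi=c\,\delta^{N+1}$, with $c$ so small that $\psi\le1$ and $|\psi'|+\psi^2\le\cR$. Riccati comparison gives
\begin{equation}\label{e.U}
\psi\le U\le C(\delta^{-1}+t^{-1}).
\end{equation}
The constancy of the Wronskian gives, for $z\in[x,y]$,
\begin{equation}\label{e.product}
J(x,y)=J(x,z)\,J(z,y)\,\det\bigl(U_x(z)+U_y(z)\bigr).
\end{equation}

Let $Y$ be a perpendicular Jacobi field on $[0,l]$ with $Y(0)=0$ and $|Y(l)|\le1$, so that $Y'=UY$. Let $Z$ be the compression of $\nabla_YU$ to $V^\perp$. It vanishes at $t=0$, and differentiating the Riccati equation gives
\[
Z'+UZ+ZU=E,\qquad\text{where $E$ is the compression of }\nabla_Y\cR+[R(V,Y),U].
\]
Let $G$ solve $G'=UG+GU-1$ with $G(l)=0$. Since $U\ge0$, we have $0\le G(t)\le l-t$. Direct differentiation gives
\[
(\tr GZ)'=\tr GE-\tr Z,\qquad(\tr GU)'=\tr G(U^2+\cR)-\tr U.
\]
Hence, for $0<t_0<l$,
\begin{equation}\label{e.variation}
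Y(\log J)=\int_0^l\tr GE\,dt,\qquad \int_{t_0}^l\tr G(U^2+\cR)\,dt\le\int_{t_0}^l\tr U\,dt .
\end{equation}
Also $|Z(l)|\le\int_0^l|E|\,dt$. By \eqref{e.U}, Lemma \ref{l.deriv} and the convexity of $|Y|$, if $l$ is bounded below then
\begin{equation}\label{e.E}
|Y(t)|\le\exp\Bigl(-\int_t^l\psi\Bigr),\qquad |E(t)|\le C\delta^{-3}\exp\Bigl(-\int_t^l\psi\Bigr).
\end{equation}

\subsection{Distortion with hyperbolicity}
For $d(x,y)\ge1$, parametrise $[y,x]$ by the distance $u$ from $y$, and set
\[
\chi(u)=\int_0^u\psi,\qquad D(y,x)=\int_0^{d(x,y)}(1+u)\,\delta^{-3}e^{-\chi(u)}\,du .
\]
As $\delta$ is Lipschitz,
\begin{equation}\label{e.Dpoint}
(1+u)\,\delta^{-2}e^{-\chi(u)}\le CD(y,x)\quad\text{for all }u.
\end{equation}

\begin{lemma}\label{l.coarse}
Let $D=D(y,x)$ and $\rho=d(y,y')\le c/D$.
\begin{enumerate}
\item Points of $[y,x]$ and $[y',x]$ at the same distance from $x$ are within $C\rho e^{-\chi(u)}$ of each other. Their values of $\delta$ agree up to a factor $1+O(\rho D)$.
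\item $D(y',x)\le CD(y,x)$ and $D(x,y')\le CD(x,y)$.
\item $|\nabla\log J(x,\cdot)|$ and $|\nabla U_x|$ are at most $CD$ at $y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Move the endpoint along $[y,y']$, extending segments slightly where needed. As long as the displacement is at most $20\rho e^{-\chi(u)}$, the value of $\delta$ changes by a factor $1+O(\rho D)$, by \eqref{e.Dpoint}. Moreover, every integral of $\psi$ changes by at most $C\rho\int e^{-\chi}\le C\rho D\le1$. The first estimate in \eqref{e.E} then improves the bound on the displacement, so this bound persists. This proves (1) and (2).

Now (3) follows from \eqref{e.variation}, \eqref{e.E} and $G\le u$. The radial derivatives, and the components of $\nabla U$ involving $V$, are $O(\delta^{-2})$.
\end{proof}

\subsection{Distortion without hyperbolicity}
We now give an estimate that remains useful near the boundary. Curves which stay very short and nearly constant will be put in a set $\sigma$, and will not affect it.

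Fix $\eta>0$ and $0<l_0\le1$. Let $x\in\T$, let $1\le W\le T$ and $W\le B\le T^{20}$, and let $\sigma$ be a possibly empty set of curves that are short at $x$. Put
\[
\delta_\sigma=\min(1,\min_{\alpha\notin\sigma}f_\alpha),\qquad \rho=T^{-2\eta}\,W^{-1}B^{-1/2}.
\]
For a constant $A\ge1$, call $y$ \emph{$A$-admissible} if $d(x,y)\le AW$ and, along $[x,y]$,
\[
\delta\ge\frac{T^{-4}}A,\qquad\int\delta_\sigma^{-4}\,dt\le AB,\qquad f_\alpha+\frac{|\zeta_\alpha(V)|}{f_\alpha}\le\frac{A\,T^{-\eta}}{W}\quad\text{for }\alpha\in\sigma .
\]

\begin{lemma}\label{l.fine}
Let $y$ be $A$-admissible with $d(x,y)\ge l_0$. Let $y(s)$, $0\le s\le\rho$, be a path from $y$ with $\|\dot y\|\le1$. Then $y(s)$ is $2A$-admissible, $J(x,y(s))$ is within a factor $2$ of $J(x,y)$, and $U_x(y(s))\le CB^{1/3}$. At corresponding points of the segments, each $f_\alpha\le 1/2$ changes by a factor $1+o(1)$.
\end{lemma}

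\begin{proof}
Parametrise all the segments with constant speed on $[0,l]$, where $l=d(x,y)$. Let $V$ be the velocity and $Y$ the variation field, so that $|Y|\le t/l$. Since $\delta_\sigma$ is Lipschitz, $\delta_\sigma^{-3}\le CB$. Points therefore move by $\rho=o(\delta_\sigma)$, which controls the curves outside $\sigma$.

We argue by continuity, assuming $2A$-admissibility. Then $\|V\|\le C/\delta_\sigma$, so $\cR\le C\delta_\sigma^{-2}$ by \eqref{e.curv}. Hence $U\le C(\delta_\sigma^{-1}+t^{-1})$ and $|Y'|\le C/\delta_\sigma$.

\emph{The curves of $\sigma$.} For $\alpha\in\sigma$, put $z=\zeta(V)$, $w=\zeta(Y)$ and $\dot z=\partial_sz$. Write $\eps=T^{-\eta}$. Then $f$ and $|z|/f$ are $O(\eps/W)$, and in particular $f$ is constant up to a factor $2$ along each segment. By \eqref{e.zeta},
\[
z'=-3i\,\frac{z\im z}f+e(V,V),\qquad \text{and both $w'$ and $\dot z$ equal }\ \zeta(Y')+O\Bigl(\frac{\eps|w|}W+f^3\Bigr).
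\]
Differentiate the first equation in $s$, using $\partial_sf=\re w$ and Lemma \ref{l.deriv} with exponent $\eta/4$:
\[
|\dot z'|\le\frac{C\eps|\dot z|}W+\frac{C\eps^2|w|}{W^2}+\frac{Cf^3}{\eps}\bigl(\|Y\|+|Y'|\bigr).
\]
Let $m$ and $m'$ be the maxima of $|w|/f$ and $|\dot z|/f$ over $t$ and over $\alpha\in\sigma$. Let $m_0=(B/W)^{1/4}\ge1$. Then $\|Y\|\le C/\delta_\sigma+m$, and $\int\delta_\sigma^{-1}\le CWm_0$ by H\"older's inequality. So the oscillation of $\dot z$ on $[0,l]$ is at most $C\eps f(m'+(m+m_0)/W)$.

Since $w(0)=0$ and $|w(l)|\le f$, the mean of $\dot z$ is at most $Cf(1/l+\eps m/W)$. Thus
\[
lm'\le C+C\eps(lm'+m+m_0),\qquad m\le Clm'+C\eps m+C,
\]
and we conclude that $m+m'\le Cm_0$. As $m_0\rho=o(\eps/W)$, both $\log f$ and $z/f$ change by $o(\eps/W)$ along the path. This closes the continuity argument. It also gives
\[
\|Y\|\le C(\delta_\sigma^{-1}+m_0),\qquad\|Y'\|\le C(\delta_\sigma^{-2}+m_0).
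\]
The perpendicular part of $Y$ obeys the same bounds. For it, the function $H=\|V\|\|Y\|+\|Y'\|$ satisfies
\[
\int H^2\,dt\le C\int\bigl(\delta_\sigma^{-4}+m_0^2\delta_\sigma^{-2}\bigr)\,dt\le CB .
\]

\emph{The Jacobian.} The radial derivative of $\log J$ is $\tr U=O(B^{1/3})$. So we may assume that $Y$ is perpendicular. The form $Q(X,\cdot)$ is non-negative, so Lemma \ref{l.deriv} and the Cauchy--Schwarz inequality give
\[
|\langle(\nabla_Y\cR)X,X\rangle|\le CT^{\eta/2}H\,|X|\sqrt{Q(X,V)}.
\]
By \eqref{e.curv}, the operator $R(V,Y)$ has norm at most $CH$. Computing in an eigenbasis of $G$, we obtain
\[
|\tr GE|\le CT^{\eta/2}H\sqrt{\tr G}\,\sqrt{\tr G(U^2+\cR)} .
\]

Let $t_0=T^{-20}$. By \eqref{e.E}, the interval $[0,t_0]$ contributes $O(1)$ to the first formula in \eqref{e.variation}. Apply the polynomial bound for $D\phi_t$ on $O(W+\log T)$ consecutive intervals, whose lengths double at first. This gives $\int_{t_0}^l\tr U\le CW\log^2T$. By the second formula in \eqref{e.variation} and Cauchy--Schwarz,
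\[
|Y(\log J)|\le CT^{\eta/2}\,B^{1/2}\,W^{1/2}\,(W\log^2T)^{1/2}=o(1/\rho).\qedhere
\]
\end{proof}

\section{Excursions}\label{s.exc}

\subsection{Moments of the number of excursions}
We keep the notation of Lemma \ref{l.fine}, and put $h=1/\log T$. For $1\le b\le T^{20}$, let $N_A(y)$ be the number of curves $\alpha\notin\sigma$ with
\[
\int_{[x,y]}f_\alpha^{-4}\,\one[f_\alpha\le Ah]\,dt\ge b/A .
\]
Let $N_A^*(v)$ be the maximum of $N_A$ over the $A$-admissible points of the ray $\gamma_v$, or $0$ if there are none. Set
\[
p=T^{3\eta}\,W^2B^{1/2}/b .
\]

\begin{proposition}\label{p.moment}
For all $k$ and $A$, we have $\int(N_A^*)^k\,d\nu_x\le C(1+p)^k$, uniformly in $x$, $\sigma$, $W$, $B$ and $b$. For fixed $x$ and $\sigma=\emptyset$, we also have $\int N_1^*\,d\nu_x\le C_x\,p$.
\end{proposition}

\begin{proof}
Define the following functions of the endpoint $y$:
\begin{gather*}
q_\alpha=\langle\Theta_\alpha,V\rangle,\qquad\omega_\alpha=\langle\nabla_{\Theta_\alpha}\Theta_\alpha,V\rangle,\qquad \Psi_A=(1+N_A)^{k-1}\,\one[\text{$A$-admissible}],\\
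e_\alpha=\omega_\alpha\,\one\bigl[\,\omega_\alpha\ge h^7/W,\ f_\alpha\le2Ah,\ |q_\alpha|\le q_0\,\bigr].
\end{gather*}
Here $q_0=C_0(\log T)/b$, with $C_0$ a large constant.

\emph{Detecting excursions.} Consider an $A$-admissible segment, and a curve $\alpha$ counted by $N_A$. Let $I_\alpha$ be the interval where $f_\alpha\le2Ah$. By Lemma \ref{l.clairaut}, $q_\alpha$ varies on $I_\alpha$ by less than any power of $1/T$. By \eqref{e.hess}, $f''\ge3q^2/f^7$. So Lemma \ref{l.convex} bounds the time with $a/2<f\le a$ by $Ca^4/\inf|q|$. Summing over dyadic $a$, we get $b/A\le C\log T/\inf|q|$. Hence $|q_\alpha|\le q_0$ on $I_\alpha$.

Suppose that $I_\alpha$ misses $[0,l_0]$; this excludes boundedly many curves. We have
\[
\omega=\cS(\Theta,V)-\tfrac12(|\Theta|^2)',
\]
and $|\Theta|^2=f^6|\nabla f|^2$ drops by at least $ch^6$ while $f$ goes from $2Ah$ to $Ah$. The times with $\omega<h^7/W$ account for at most $Ah^7$ of the integral of $\omega$. Therefore $\int_{I_\alpha}e_\alpha\,dt\ge h^7$.

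Order these curves by the left endpoints of their intervals. At any time in the $j$-th interval, all but at most $n$ of the first $j$ intervals have ended, and so $N_A\ge j-n$. Since $m^k\le k\sum_{j\le m}j^{k-1}$, it follows that
\[
(N_A^*)^k\le C+Ch^{-7}\int_{t\ge l_0}\sum_\alpha e_\alpha\Psi_A\,dt .
\]
Integrating over directions, we have to bound $\sum_\alpha\int e_\alpha\Psi_AJ(x,y)^{-1}\,dy$ over $d(x,y)\ge l_0$.

\emph{Twisting the endpoint.} Fix $\alpha$. Let $y(s)$, $0\le s\le\rho$, be the orbit of $y$ under the flow of $\Theta$, and suppose that the integrand is non-zero somewhere on it. Lemma \ref{l.fine} applies to the whole arc. It shows that
\[
(\Psi_AJ^{-1})(y(s))\le2(\Psi_{2A}J^{-1})(y)
\]
wherever the integrand is non-zero.

Commuting covariant derivatives gives
\[
\langle\nabla^2_{\Theta,\Theta}\Theta,X\rangle=(\nabla_\Theta\cS)(\Theta,X)-\tfrac12(\nabla_X\cS)(\Theta,\Theta).
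\]
So $|\nabla_\Theta\nabla_\Theta\Theta|\le C$ on the arc, by Lemma \ref{l.deriv}. Hence $|\partial_s\omega|\le C(1+|U|)\le CB^{1/3}$. As $\rho B^{1/3}=o(h^7/W)$, we have $\omega>0$ on the whole arc. By convexity of the distance,
\[
\partial_sq=\Hess d(x,\cdot)(\Theta,\Theta)+\omega\ge\omega>0 .
\]
Thus $q$ is increasing along the arc, and $\int_0^\rho e_\alpha\,ds\le2q_0$.

The flow of $\Theta$ preserves the volume and $f_\alpha$. Averaging over $s$, we get
\[
\int_{d(x,y)\ge l_0} e_\alpha\Psi_AJ^{-1}\,dy\le\frac{4q_0}\rho\int_{f_\alpha\le2Ah}\Psi_{2A}J^{-1}\,dy .
\]
At most $n/2$ curves are short at any point, and admissible segments have length $O(W)$. Since $h^{-7}q_0W/\rho\le p$, summing over $\alpha$ gives
\[
\int(N^*_A)^k\,d\nu_x\le C+Cp\int(1+N_{2A}^*)^{k-1}\,d\nu_x .
\]
With $l_0=1$, the first claim follows by induction on $k$. For the second, take $k=1$ and $l_0=c\,\delta(x)$. No curve is then excluded, so the additive constant disappears.
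\end{proof}

\subsection{Proof of Theorem \ref{t.ld}}
Fix a small $\kappa>0$. We show that, outside a set of measure smaller than any power of $1/T$, no initial segment is $(T,2\kappa)$-crowded. The parameter $\eta$ of Proposition \ref{p.moment} will be much smaller than $\kappa$.

All intervals denoted $I$ or $I'$ below have integer endpoints in $[0,T]$, and $\delta\ge T^{-4}$ on them. Put $B^h_\alpha(I)=\int_If_\alpha^{-4}\one[f_\alpha\le h]\,dt$. Call $\alpha$ \emph{frozen} on an interval of length $l$ if $f_\alpha+|\zeta_\alpha(\dot\gamma)|/f_\alpha\le T^{-\eta}/l$ on it. This property passes to subintervals.

Apply Proposition \ref{p.moment} at the left endpoint of $I$, using the invariance of $\mu$ and Markov's inequality with $k$ large. There are polynomially many choices of $I$ and of dyadic $B$ and $b$, and boundedly many choices of $\sigma$. So, outside a set of measure smaller than any power of $1/T$, the following holds for every $I$, every set $\sigma$ of curves frozen on $I$, and every $b\ge1$:
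\begin{equation}\label{e.count}
\#\{\alpha\notin\sigma:B_\alpha^h(I)\ge b\}\le T^{5\eta}\bigl(1+|I|^2B^{1/2}/b\bigr),\qquad B=\int_I\delta_\sigma^{-4}\,dt .
\end{equation}
The rest of the proof is deterministic.

\emph{Step 1: the largest excursions are few.} Let $|I|\le W$ and $b_*\ge W^5$, and suppose that $B_\alpha^h(I)\le b_*$ for all $\alpha\notin\sigma$. We have $B\le h^{-4}W+\sum_{\alpha\notin\sigma}B^h_\alpha(I)$. Summing \eqref{e.count} over dyadic $b$ gives $B\le T^{6\eta}(b_*+W^2B^{1/2})$, and so $B\le T^{13\eta}b_*$. Using \eqref{e.count} again,
\begin{equation}\label{e.few}
\#\{\alpha\notin\sigma:B_\alpha^h(I)\ge b_*^{9/10}\}\le T^{12\eta}.
\end{equation}

\emph{Step 2: freezing a curve.} Let $|I|\le W$. For any $\alpha$, we can cut $I$ at $CT^\eta\log T$ points so that, on each piece, either $\alpha$ is frozen or $f_\alpha\ge T^{-\eta}/2W$.

Indeed, by convexity, the set where $f_\alpha\le T^{-\eta}/2W$ is a union of $O(\log T)$ intervals on which $a/2\le f\le a$ for some $a\le 1/W$. Take one of them, of length $l$. On its middle third, $|f'|\le3a/l$, and so $\int df(i\dot\gamma)^2/f\le Ca/l$ by \eqref{e.hess}. Thus $|\zeta(\dot\gamma)|\le Ca/l$ at some time. This bound holds on the whole interval, because $|\zeta(\dot\gamma)|'=O(a^3)$ and $al\le1$. So $\alpha$ is frozen on each of $CT^\eta$ equal pieces of the interval.

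\emph{Step 3: one window.} We claim that, if $T^\kappa\le W\le T$ and $|I|\le W$, then
\begin{equation}\label{e.window}
\#\{\alpha:B_\alpha^h(I)\ge T^\kappa W^{9/2}\}\le T^\kappa .
\end{equation}
Let $b_\infty=16T^{4\eta}W^5$, $b_0=T^{17}$ and $b_{j+1}=\max(b_j^{9/10},b_\infty)$. This sequence reaches $b_\infty$ after a number of steps bounded in terms of $\kappa$ alone.

At stage $j$ we have a family of intervals $I'\subset I$. Each has a set of frozen curves, and all other curves satisfy $B_\alpha^h(I')\le b_j$. We start with $I$ and the empty set. By \eqref{e.few}, at most $T^{12\eta}$ of the other curves exceed $b_{j+1}$ on $I'$. Apply Step 2 to them, and discard the unit intervals that contain a cut point. On each remaining piece, each of these curves is either frozen or has $B^h_\alpha\le b_\infty$. This is stage $j+1$.

At the last stage, the numbers of intervals, of discarded unit intervals and of frozen curves are at most $T^{C_\kappa\eta}$. Boundedly many curves have $f_\alpha\le h$ somewhere in a given unit interval. If $\eta$ is small, any other curve counted in \eqref{e.window} has $B_\alpha^h(I')\ge b_\infty^{9/10}$ on one of the final intervals. So \eqref{e.few} proves the claim.

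\emph{Step 4: conclusion.} Consider an initial segment of length at most $T$ on which $\delta\ge T^{-4}$. We want to show that at most $T^{2\kappa}(1+Tb^{-2/9})$ curves have size at least $b$. For $b\le T^{7\kappa}$, the trivial bound $CT$ suffices.

Otherwise, let $W$ be the integer part of $\min(T,(T^{-\kappa}b/2)^{2/9})$. Divide the segment into intervals $I$ of length at most $W$ and a remainder of length less than $1$. At most $CT/W$ curves have $f_\alpha\le1/2$ at a division point or in the remainder. By convexity, any other curve acquires all of its size in a single $I$. If this size is at least $b$, then
\[
B_\alpha^h(I)\ge b-h^{-4}W\ge T^\kappa W^{9/2}.
\]
By \eqref{e.window}, the total count is at most $CT^{1+\kappa}/W$, as required. \qed

\begin{remark}\label{r.stable}
Crowding is stable. Suppose that a segment with $\delta\ge T^{-3}$ is $(T,2\eta)$-crowded, and move its endpoints by at most $T^{-4}$. Then the new segment is $(T',\eta)$-crowded for all $T'\in[2T,4T]$. Indeed, the relevant $b$ is at least $T^\eta$. All but $CT/b$ of the curves of size at least $b$ acquire half of their size where $f_\alpha\le1/4$, and these keep a size of at least $b/4$.
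\end{remark}

\section{Returns to compact sets}\label{s.return}

\subsection{Good times}
Fix a small $\eps>0$ and put $L=\lceil T^{(N+3)\eps}\rceil$. An integer $t\in[L,T-L]$ is a \emph{good time} for a geodesic if $\delta\ge L^{-2}$ on $[t-L,t+L]$, and the integral of $\psi$ over each half of this interval is at least $T^\eps$. For a segment of the geodesic that starts at a good time, in either direction, has length at most $2T$ and satisfies $\delta\ge T^{-4}$, we have
\begin{equation}\label{e.good}
D\le L^9 .
\end{equation}

\begin{lemma}\label{l.good}
For every small $\eps>0$, there are $\eta,\kappa>0$ with the following property. Suppose that a segment of length $T$ satisfies $\delta\ge T^{-4}$, is not $(T,\eta)$-crowded, and spends time at most $T^{1-\eps}$ in $\{\delta\le T^{-1+2\eps}\}$. Then every subinterval of length $T^{1-\kappa}$ contains a good time.
\end{lemma}

\begin{proof}
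We first bound the time spent in $\{T^{-1+2\eps}<\delta\le T^{-\eps}\}$. By Lemma \ref{l.active}, it is at most $\sum_a\sum_\alpha\tau_{\alpha,a}$. Here $a$ is dyadic in $[T^{-1+2\eps},2T^{-\eps\eps'}]$, and $\tau_{\alpha,a}$ is the time during which $\alpha$ is active and $a/2<f_\alpha\le a$. By \eqref{e.active},
\[
\tau_{\alpha,a}\le Ca^{-1-\eps}\le CT^{1-\eps}.
\]

For given $a$, the terms smaller than $2a^4$ contribute $O(Ta^4)$. A curve with $\tau<\tau_{\alpha,a}\le2\tau$ has size at least $\tau a^{-4}$. As the segment is not crowded, for $\tau\ge a^4$ these curves contribute at most
\[
2T^\eta\bigl(\tau+T\tau^{7/9}a^{8/9}\bigr)\le CT^\eta\bigl(T^{1-\eps}+Ta^{1/10}\bigr),
\]
provided that $\eps\le1/70$. Sum over dyadic $\tau$ and $a$. For small $\eta$ and $\kappa$, the total time in $\{\delta\le T^{-\eps}\}$ is at most $T^{1-2\kappa}$.

Now divide $[0,T]$ into blocks of length $2L$. Discard the blocks that spend more than a quarter of their time in $\{\delta\le T^{-\eps}\}$. Their total length is at most $4T^{1-2\kappa}$.

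If a remaining block meets $\{\delta\le L^{-2}\}$, then it contains an endpoint of an interval $\{f_\alpha\le L^{-2}\}$. Such a curve has size at least $cL^6$. So these blocks have total length at most $CT^\eta(L+TL^{-1/3})$, which is at most $T^{1-2\kappa}$ after decreasing $\eta$ and $\kappa$. The midpoint of every other block is a good time.
\end{proof}

By Theorem \ref{t.ld}, \eqref{e.vol} and Markov's inequality, the hypotheses of the lemma fail on a set of Liouville measure
\begin{equation}\label{e.fail}
O(T^{-11})+O(T^{\eps}\,T^{-4+8\eps})=O(T^{-7/2}).
\end{equation}

\subsection{Decoupling}
Where $D$ is small, the past and the future are independent up to a controlled factor.

\begin{lemma}\label{l.decouple}
Let $l_-,l_+,K\ge1$ and $E,E_-,E_+\subset T^1M$. Suppose that the following holds for all $v\in E$, with $z=\gamma_v(0)$, for all $x\in\gamma_v[-l_--1,-l_-]$ and $y\in\gamma_v[l_+,l_++1]$:
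\begin{itemize}
\item $D(z,x)\le K$ and $D(z,y)\le K$;
\item whenever $d(z,z')\le c/K$, the final vector of $[x,z']$ is in $E_-$ and the initial vector of $[z',y]$ is in $E_+$.
\end{itemize}
Then $\mu(E)\le CK^C\mu(E_-)\mu(E_+)$.
\end{lemma}

\begin{proof}
By \eqref{e.Dpoint}, $\delta(z)\ge cK^{-1/2}$. So it suffices to treat the vectors of $E$ based in one of $CK^C$ balls $O\subset\T$, of radius $cK^{-C}$, that project to $M$ with bounded multiplicity. Let $O_-$ and $O_+$ be the sets of the corresponding points $x$ and $y$.

The map $(v,s,s')\mapsto(\gamma_v(-s),\gamma_v(s'),s)$ carries $dv\,ds\,ds'$ to $J(x,y)^{-1}dx\,dy\,ds$. By \eqref{e.U}, \eqref{e.product} and Lemma \ref{l.coarse}, we have $J(x,y)\ge cK^{-C}J(x,z')J(z'',y)$ for all $z',z''\in O$. So the measure of our vectors is at most
\[
CK^C\int_{O_-}\frac{dx}{J(x,z')}\int_{O_+}\frac{dy}{J(z'',y)}\le CK^C\,\nu_{z'}(E_-)\,\nu_{z''}(E_+).
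\]
Now average over $z'$ and $z''$ in $O$.
\end{proof}

\subsection{A fixed compact set}
Define
\[
\Phi(v)=\max_{|t|\le1}\log^2\delta(\gamma_v(t)).
\]
This function is integrable, by \eqref{e.vol}.

\begin{proposition}\label{p.fixed}
There is $K_0$ such that $\mu\{v:\int_0^T\Phi(\phi_tv)\,dt>K_0T\}\le T^{-3}$ for all $T\ge1$.
\end{proposition}

\begin{proof}
Let $\pi(T,K)$ be the measure of the set where the average of $\Phi$ on $[0,T]$ exceeds $K$. Take $\eps$ small, and take $\kappa\le1/8$ as in Lemma \ref{l.good}. We claim that, for $T\ge T_0$ and all $K\ge0$,
\begin{equation}\label{e.recursion}
\pi(T,K+T^{-\kappa/2})\le CT^{-7/2}+T^{3/2}\,\pi(T^{7/8},K)^2 .
\end{equation}

By \eqref{e.fail}, we may assume that the conclusion of Lemma \ref{l.good} holds and that $\delta\ge T^{-4}$ on $[-1,T+1]$. Then $\Phi\le16\log^2T$ on $[0,T]$. Divide $[0,T]$ into blocks of length $T^{7/8}$ and a remainder. Call a block \emph{heavy} if the average of $\Phi$ on it exceeds $K+T^{-\kappa/2}/2$.

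Suppose that the average on $[0,T]$ exceeds $K+T^{-\kappa/2}$. Then the heavy blocks have total length at least $cT^{1-\kappa/2}/\log^2T$. So there are two heavy blocks, neither first nor last, and a good time $t$ between them at distance more than $L+2$ from both. There are at most $T^{5/4}$ choices for the two blocks and $t$.

Fix one choice, and apply Lemma \ref{l.decouple} at time $t$, with $x\in\gamma_v[0,1]$, $y\in\gamma_v[T-1,T]$ and the bound \eqref{e.good}. By Lemma \ref{l.coarse}, moving $z$ to $z'$ displaces the geodesic near each heavy block by $O(e^{-T^\eps})$, after a time shift of at most $1$. The integral of $\Phi$ over the block changes by $O(\log^2T)$, so its average stays above $K$. We may therefore take for $E_\pm$ two sets of measure $\pi(T^{7/8},K)$. The factor lost is $CL^C\le T^{1/4}$ if $\eps$ is small. This proves \eqref{e.recursion}.

By Markov's inequality, there is $K'$ with $\pi(T,K')\le T^{-3}$ for $1\le T\le T_0$. Define $K(T)=K'$ in this range, and $K(T)=K(T^{7/8})+T^{-\kappa/2}$ beyond it. Then $K(T)$ is bounded. If $T_0$ is large, \eqref{e.recursion} gives $\pi(T,K(T))\le T^{-3}$ by induction.
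\end{proof}

We shall use the following sets, which play the role of Pesin sets:
\[
P_K=\Bigl\{v:\int_{-u}^u\Phi(\phi_tv)\,dt\le Ku\ \text{ for all }u\ge1\Bigr\}.
\]
They are relatively compact, and $\mu(P_K)\to1$ as $K\to\infty$ by the maximal ergodic theorem. For $v\in P_K$, we have $\log^2\delta(\gamma_v(u))\le K(1+|u|)$, and $\psi$ is bounded below during at least half of each interval $[0,u]$ or $[-u,0]$ with $u\ge1$. Hence
\begin{equation}\label{e.pesin}
D(\gamma_v(0),\gamma_v(u))\le C_K\quad\text{for all $v\in P_K$ and $|u|\ge1$}.
\end{equation}

\section{Applications}\label{s.app}

\subsection{Rays from a given point}
Fix $x\in\T$. For an infinite ray from $x$, put $D(v)=\sup_lD(x,\gamma_v(l))$.

\begin{proposition}\label{p.ray}
For $\nu_x$-almost every $v$, the ray $\gamma_v$ is infinite and $D(v)<\infty$.
\end{proposition}

\begin{proof}
Let $\tau=\tau(v)$ be the first time at which some curve reaches size $T^{9/2}$, or $\tau=T$ if this does not happen earlier. To reach $f_\alpha=a$ requires a size of at least $ca^{-3}$. So $\gamma_v$ exists on $[0,\tau]$, and $\delta\ge cT^{-3/2}$ there. Fix a small $\eta>0$.

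Let $Z$ be the set of $v$ such that $\gamma_v[0,\tau]$ is $(T,2\eta)$-crowded. Let $Z'$ be the set of points $\gamma_v(t)$ with $v\in Z$ and $\tau-T^{-4}\le t\le\tau$. For $y\in Z'$ we have $D(x,y)\le T^7$. If $d(x,x')\le T^{-8}$, then $J(x',y)\le CJ(x,y)$ by Lemma \ref{l.coarse}, and $[x',y]$ is $(2T,\eta)$-crowded by Remark \ref{r.stable}. So
\[
T^{-4}\nu_x(Z)\le C\int_{Z'}\frac{dy}{J(x',y)}\le CT\,\nu_{x'}\{w:\gamma_w\text{ has a $(2T,\eta)$-crowded initial segment}\}.
\]
Average over $x'$ and apply Theorem \ref{t.ld}. This shows that $\nu_x(Z)$ is smaller than any power of $1/T$.

For $v\notin Z$, summing sizes dyadically gives
\[
\int_0^\tau\delta^{-4}\,dt\le B:=T^{9/2+3\eta}.
\]
Thus $\gamma_v(\tau)$ is $1$-admissible, with $W=T$ and $\sigma=\emptyset$. If $\tau<T$, then $N_1^*(v)\ge1$ for $b=T^{9/2}/2$. By Proposition \ref{p.moment}, this has probability at most $C_xT^{-1/4+5\eta}$.

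In the remaining case, $\tau=T$, and the time spent in $\{\delta\le T^{-1+2\eps}\}$ is at most $BT^{-4+8\eps}\le T^{1-\eps}$. Lemma \ref{l.good} provides a good time, so $\int_0^T\psi\ge T^\eps$.

Apply the Borel--Cantelli lemma along $T=2^j$. For almost every $v$ and all large $u$, we get $\delta(\gamma_v(u))\ge u^{-2}$ and $\chi(u)\ge(u/2)^\eps$. So $D(v)$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.sphere}]
Since $\mu$ is a probability measure, it is enough to treat compactly supported $F$. Let $Z\subset T^1_x\T$ be a compact set of positive measure on which $D\le K$. Let $d(x,x')\le\rho$, where $\rho K$ is small.

For $v\in Z$, convexity shows that the initial vector of $[x',\gamma_v(l)]$ converges as $l\to\infty$, uniformly in $v$. Call the limit $H_{x'}v$. The map $H_{x'}$ is continuous and injective. By Lemma \ref{l.coarse} and \eqref{e.Dpoint}, $D(H_{x'}v)\le CK$, and the distance between the two rays tends to $0$ after a time shift of at most $\rho$.

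For compact $Z_0\subset Z$, let $Z_l=\{\gamma_v(t):v\in Z_0,\ l\le t\le l+1\}$. By Lemma \ref{l.coarse},
\[
\int_{Z_l}\frac{dy}{J(x,y)}\le e^{CK\rho}\int_{Z_l}\frac{dy}{J(x',y)} .
\]
Seen from $x'$, the set $Z_l$ lies at distances in $[l-\rho,l+1+\rho]$ and in directions within $o(1)$ of $H_{x'}Z_0$. Letting $l\to\infty$, we get $\nu_x(Z_0)\le e^{CK\rho}\nu_{x'}(H_{x'}Z_0)$. The same argument applies with $x$ and $x'$ exchanged.

Thus, on the set $\widehat Z=\{H_{x'}v:v\in Z,\ d(x,x')\le\rho\}$, the Liouville measure is proportional to $dx'\,d\nu_x(v)$ up to a factor $e^{\pm CK\rho}$. In particular, $\widehat Z$ has positive measure.

If no vector of $Z$ equidistributes, then neither does any vector of $\widehat Z$, contradicting ergodicity. With Proposition \ref{p.ray}, this proves the first claim.

By mixing \cite{BMW}, the average of $F\circ\phi_T$ over $\widehat Z$ tends to $\int F\,d\mu$. As $T\to\infty$, this average differs from the $\nu_x$-average over $Z$ by an amount that tends to $0$ with $\rho$. So the latter also tends to $\int F\,d\mu$. Finally, let $\nu_x(Z)\to1$.
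\end{proof}

\subsection{Closed geodesics do not escape}
Let $m_T$ be the flow-invariant measure
\[
m_T(F)=\sum_{g\in\cP_T}\Lambda(g)^{-1}\int_gF .
\]
For $z$ on the axis of $g$, let $U^u=\lim_kU_{g^{-k}z}$ be the unstable solution of the Riccati equation. Then $\Lambda(g)=\exp\int_0^{|g|}\tr U^u$, and the Wronskian gives
\begin{equation}\label{e.Lambda}
\Lambda(g)=J(z,gz)\,\det\bigl(U^u(z)+U_{gz}(z)\bigr).
\end{equation}

\begin{lemma}\label{l.open}
Let $\cP'\subset\cP_T$ and $E\subset T^1M$. Suppose that each class in $\cP'$ has a representative $g$ and a point $z$ on its axis such that $D(z,g^{\pm1}z)\le K$, and such that $E$ contains the initial vector of $[x,gy]$ for all $x,y$ within $c/K$ of $z$. Then
\[
\sum_{g\in\cP'}\Lambda(g)^{-1}\le CK^C\mu(E).
\]
\end{lemma}

\begin{proof}
Let $O$ be the ball about $z$ of radius $cK^{-C}$. Let $v$ and $t$ be the initial vector and the length of $[x,gy]$, for $x,y\in O$. By Lemma \ref{l.coarse} at both ends, \eqref{e.U} and \eqref{e.Lambda}, these pairs $(v,t)$ have measure
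\[
\int_{O\times O}\frac{dx\,dy}{J(x,gy)}\ge\frac{cK^{-C}}{\Lambda(g)} .
\]
They project into $E\times[T-1,T+\Delta+1]$. Each point of this set is obtained boundedly many times, because $g^{-1}\gamma_v(t)$ is within $2cK^{-C}$ of $\gamma_v(0)$.
\end{proof}

\begin{proposition}\label{p.tight}
There is $C_1$ such that, for every $K$,
\[
m_T(T^1M\setminus P_K)\le\frac{C_1}K\,m_T(T^1M)+o(1)\quad\text{as }T\to\infty.
\]
\end{proposition}

\begin{proof}
Choose a small $\eps$ with $\xi/2<1-2\eps$, and let $\eta$ be given by Lemma \ref{l.good}. Along the geodesics of $\cP_T$ we have $\delta\ge T^{-\xi/2}$, so $D(z,g^{\pm1}z)\le T^6$ for every $z$ on the axis.

Consider first the classes for which some period $[z,gz]$ is $(|g|,\eta)$-crowded. By Lemma \ref{l.open} with $K=T^6$, Remark \ref{r.stable} and Theorem \ref{t.ld}, their mass is smaller than any power of $1/T$.

Every other class satisfies the hypotheses of Lemma \ref{l.good}, since it never enters $\{\delta\le|g|^{-1+2\eps}\}$. So it has a good time, and there $D(z,g^{\pm1}z)\le T^{C\eps}$ by \eqref{e.good}. Suppose that the integral of $\Phi$ over a period exceeds $K_1T$, where $K_1$ is a large constant. Along the segments $[x,gy]$ of Lemma \ref{l.open}, $\delta$ changes by at most a factor $2$. So their initial vectors satisfy $\int_0^T\Phi\circ\phi_t\,dt>K_0T$. By Proposition \ref{p.fixed}, these classes have mass at most $CT\cdot T^{C\eps}\cdot T^{-3}=o(1)$.

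On each remaining closed geodesic, the average of $\Phi$ is at most $K_1$. By the Hardy--Littlewood maximal inequality, the proportion of its length outside $P_K$ is at most $CK_1/K$.
\end{proof}

\subsection{Counting}
We finish with a version of Margulis's argument \cite{Mar}, in which a closing lemma in the style of Katok \cite{Kat} replaces uniform hyperbolicity.

Fix a continuous function $k\ge0$ supported in $[0,1]^2$, with $\int k(|X|,|Y|)=1$ over $\mathbb R^n\times\mathbb R^{n-1}$. For unit vectors $v,w$ based at nearby points $x,y$, put
\[
k_\rho(v,w)=\rho^{1-2n}\,k\bigl(d(x,y)/\rho,\ |v-w|/\rho\bigr),
\]
comparing the vectors by parallel transport. Given $g\in\Gamma$, write $v(x,y)$ for the initial vector of $[x,gy]$, and $w(x,y)$ for the final vector of $[g^{-1}x,y]$.

In the next lemma $K$ is fixed and constants depend on it. We take $\rho$ small and then $T$ large, and $o(1)$ refers to the limit $T\to\infty$ followed by $\rho\to0$.

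\begin{lemma}\label{l.close}
\begin{enumerate}
\item Suppose that $d(x,gy)\ge T/2$, that $D(x,gy)$ and $D(gy,x)$ are at most $K$, and that $k_\rho(v(x,y),w(x,y))\ne0$. Then $g$ has an axis passing within $C\rho$ of $x$.
\item Suppose that $z$ lies on the axis of $g$, that $|g|\ge T/4$, and that $D(z,g^{\pm1}z)\le K$. Let $\Sigma$ be the disc about $z$ normal to the axis, of radius $C_2\rho$, where $C_2$ is any sufficiently large constant. Then
\[
\int_\Sigma\int_\T\frac{k_\rho(v(x,y),w(x,y))}{J(x,gy)}\,dy\,dx=\frac{1+o(1)}{\Lambda(g)} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{l.coarse}, the bounds on $D$ persist up to a constant on balls of definite size about the endpoints. On these balls $J$ has bounded logarithmic derivative, and $U_{gy}(x)$ and $U_{g^{-1}x}(y)$ lie between two positive constants. The derivative of $v$ in $x$ is $-U_{gy}$, and the derivative of $w$ in $y$ is $U_{g^{-1}x}$. The derivative of $v$ in $y$ and that of $w$ in $x$ are $O(1/T)$, by \eqref{e.E} and \eqref{e.Dpoint}.

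(1) The function $z\mapsto d(z,gz)$ has gradient $w(z,z)-v(z,z)$, which is $O(\rho)$ at $x$. On a small geodesic disc through $x$ normal to $v$, its Hessian is therefore bounded below by a positive constant. So the restriction to the disc has a critical point $z$ within $C\rho$ of $x$. At $z$, the unit vectors $v(z,z)$ and $w(z,z)$ are nearly normal to the disc, point to the same side and have the same tangential part. Hence they are equal, and the translates of $[z,gz]$ form an axis.

(2) Use Fermi coordinates $x=(0,X)$ and $y=(s,Y)$ about the axis. Put $U_\pm=U_{g^{\pm1}z}(z)$. Up to $o(\rho)$, the pair $(y-x,w-v)$ equals
\[
(s,\ Y-X,\ U_-Y+U_+X).
\]
This linear map of $(s,X,Y)$ has a bounded inverse, and its determinant has modulus $\det(U_-+U_+)$. So the integral equals
\[
\frac{1+o(1)}{J(z,gz)\det(U_-+U_+)}.
\]
The Riccati equation gives $0\le U_--U^u(z)\le1/|g|$. Now apply \eqref{e.Lambda}.
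\end{proof}

\begin{proof}[Proof of Theorem \ref{t.closed}]
Let $F\ge0$ be continuous with compact support. Write $F=\sum_{g\in\Gamma}\varphi\circ g$, with $\varphi\ge0$ continuous and compactly supported on $T^1\T$. Then $m_T(F)$ is the sum of $\Lambda(g)^{-1}\int_{\mathrm{axis}(g)}\varphi$ over all elements $g$ whose class lies in $\cP_T$.

Choose non-negative, continuous, compactly supported functions $\varphi_-\le\varphi\le\varphi_+$ and $\theta_-\le\one_{(0,\Delta]}\le\theta_+$. We require that these inequalities persist when the arguments are moved by a sufficiently small amount. The integrals of $\varphi_\pm$ and $\theta_\pm$ can be taken arbitrarily close to $\int\varphi$ and $\Delta$. Put
\[
I_\pm=\sum_{g\in\Gamma}\iint\varphi_\pm(v)\,\theta_\pm(t-T)\,k_\rho(v,g^{-1}\phi_tv)\,dv\,dt ,
\]
where $dv$ is the unnormalised Liouville measure. In the variables $x=\gamma_v(0)$ and $y=g^{-1}\gamma_v(t)$, we have $dv\,dt=J(x,gy)^{-1}dx\,dy$. Let $F_\pm=\sum_g\varphi_\pm\circ g$.

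\emph{Upper bound.} The kernel $k_\rho$ is a uniform limit of finite sums of product functions. So mixing \cite{BMW} gives
\[
I_+=\int\theta_+\int F_+\,d\mu+o(1).
\]
For each $g$, keep only those $x$ that lie on the disc $\Sigma$ at a point of the axis whose tangent vector is in $P_K$. By \eqref{e.pesin} and Lemma \ref{l.close}(2), $I_+\ge(1-o(1))\,m_T(F\one_{P_K})$. Hence
\[
\limsup_{T\to\infty} m_T(F\one_{P_K})\le\Delta\int F\,d\mu.
\]
Taking $F\le1$ with $F=1$ on $P_K$, we get $\limsup m_T(P_K)\le\Delta$. Proposition \ref{p.tight}, with $K\to\infty$, now gives
\begin{equation}\label{e.mass}
\limsup_{T\to\infty}m_T(T^1M)\le\Delta .
\end{equation}

\emph{Lower bound.} In $I_-$, keep only the pairs $(v,t)$ such that $v$ and $\phi_tv$ project into $P_K$, and the systole is at least $4T^{-\xi}$ on $\gamma_v[0,t]$. Call the result $I'_-$. By \eqref{e.vol}, the last condition removes a set of measure $O(T^{1-3\xi/2})$. This tends to $0$ because $\xi>2/3$, while the integrand is bounded for fixed $\rho$. By mixing, and because $k_\rho$ is an approximate identity,
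\[
I'_-=\int\theta_-\int_{P_K}F_-\,d\mu+o(1).
\]
Suppose that $(g,v,t)$ contributes to $I'_-$. By \eqref{e.pesin} and Lemma \ref{l.close}(1), $g$ has an axis whose nearest point $z$ to $x$ is within $C\rho$. By Lemma \ref{l.coarse}, $D(z,g^{\pm1}z)$ is bounded and the systole along the axis is at least $T^{-\xi}$. Also $|g|=t+O(\rho)$. So the class of $g$ lies in $\cP_T$, and Lemma \ref{l.close}(2) gives $I'_-\le(1+o(1))\,m_T(F)$. Letting $K\to\infty$, we obtain
\[
\liminf_{T\to\infty}m_T(F)\ge\Delta\int F\,d\mu .
\]
Together with \eqref{e.mass}, this shows that $m_T(F)\to\Delta\int F\,d\mu$ for all bounded continuous $F$.

Finally, let $m_T'$ be the part of $m_T$ carried by the classes along which the average of $F$ exceeds $\int F\,d\mu+\eps$. The measures $m'_T$ are tight, and any limit $m'$ is invariant and at most $\Delta\mu$. By ergodicity, $m'$ is a multiple of $\mu$. Since $m'(F)\ge(\int F\,d\mu+\eps)\,m'(1)$, it must vanish. The same applies to $-F$, which proves the last assertion.
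\end{proof}

\begin{remark}\label{r.cutoff}
The condition $\xi<2$ was used only in Proposition \ref{p.tight}. In non-exceptional moduli spaces, there are geodesics that follow a boundary stratum for a time of order $T$, with systole of order $T^{-2}$. They form a set whose measure is only polynomially small \cite{BMMW1}. A closed geodesic of this kind need not have a good time, and the factor lost in Lemma \ref{l.open} is then too large for our argument.
\end{remark}

\end{document}
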